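\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pd}{\partial}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title[Schr\"odinger-type equations on closed manifolds]{A spectral condition for the well-posedness of Schr\"odinger-type equations on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Schr\"odinger equation with a first order term is studied on closed Riemannian manifolds. The Mizohata--Ichinose condition along geodesics is necessary for $L^2$ well-posedness, and on the flat torus it is also sufficient. It is shown that on every closed manifold of dimension at least two sufficiency fails for some metric, even if any finite loss of derivatives is allowed. A necessary and sufficient condition is found for real rotation invariant first order terms on a class of surfaces that contains all analytic convex surfaces of revolution with an equatorial plane of symmetry. The missing requirement is that a certain non-self-adjoint anharmonic oscillator has real and simple spectrum.
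\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the Cauchy problem
\begin{equation}\label{eq}
\begin{cases}
Lu=F \text{ for } (t,x)\in(0,T]\times M\\
u(0,x)=u_0(x)
\end{cases}
\qquad\text{where } L=i\pd_t+\Delta+B+c.
\end{equation}
Here $M$ is a Riemannian manifold, closed unless stated otherwise, $\Delta$ is its Laplacian, $B$ is a smooth complex vector field and $c$ is a smooth complex function on $M$.

The real part of $B$ costs a derivative in the energy estimate. Terms of this kind arise whenever a Schr\"odinger equation with derivatives in the nonlinearity is linearized. According to geometrical optics, the mass of a wave packet that travels along a unit speed geodesic $\gamma$ is multiplied by $\exp(-\int\langle\re B,\dot\gamma\rangle)$. High frequency packets cover long distances in a short time, so one is led to the condition
\begin{equation}\label{I}\tag{I}
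\sup_{\gamma,\ s>0}\ \Big|\int_0^s\langle \re B,\dot\gamma(s')\rangle\,ds'\Big|<\infty .
\end{equation}

On Euclidean space this condition goes back to Takeuchi \cite{Tak} and Mizohata \cite{Miz}. It is necessary for $L^2$ well-posedness, it is sufficient on the line, and it is sufficient in higher dimensions if the derivatives of $B$ are uniformly integrable along rays. Ichinose extended the necessity to variable coefficients \cite{Ich87} and to Riemannian manifolds \cite{Ich88}. Sufficient conditions for variable metrics, such as those of Doi \cite{Doi}, use local smoothing and require that geodesics escape to infinity. On a closed manifold all geodesics are trapped. Nevertheless, Chihara \cite{Chi} proved that on the flat torus \eqref{I} is necessary and sufficient, and is equivalent to $\re B$ being a gradient. See \cite{JO}, \cite{KO} for recent nonlinear counterparts of these results. To our knowledge, it has remained open whether \eqref{I} is sufficient on a general closed manifold.

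Here this question is answered in the negative, on every closed manifold of dimension at least two. There are real analytic counterexamples on a convex surface, and on tori that are arbitrarily close to flat. For real invariant vector fields on symmetric surfaces of revolution the correct condition is then identified. It consists of \eqref{I} and a condition on the spectrum of
\begin{equation}\label{Kk}
K_\kappa=-\pd_y^2+y^{2m}+i\kappa y^{m-1}\quad\text{on }L^2(\R),
\end{equation}
where $m$ and $\kappa$ are read off from the Taylor expansions of the metric and of $B$ at the equator. Well-posedness can be lost by multiplying $B$ by a real constant. Hence no condition that is invariant under such multiplication, as \eqref{I} is, can characterize it.

Well-posedness is proved by energy estimates with two gauges. Away from the equator a pseudodifferential gauge is used, as in \cite{Miz}, \cite{Doi}. At the equator its symbol stays bounded but may be discontinuous, and it is replaced by an imaginary power of a first order operator. Ill-posedness is proved by constructing growing approximate solutions that concentrate on the equator.

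Section 2 contains the statements. The sufficient condition is established in Section 3, and Section 4 gives its necessity and the counterexamples.

\section{Main results}
The $L^2$ norm and pairing are written $\norm{\cdot}$ and $(\cdot,\cdot)$, and $H^\infty=\bigcap_N H^N$. The problem \eqref{eq} is \textit{well-posed in $L^2$} if for all $u_0\in L^2$ and $F\in L^1_{[0,T]}L^2$ it has a unique distributional solution $u\in C^0_{[0,T]}L^2$. In that case the closed graph theorem gives
\begin{equation}\label{est}
\sup_{0\le t\le T}\norm{u(t)}\le C\Big(\norm{u_0}+\int_0^T\norm{F(t)}\,dt\Big).
\end{equation}
As the coefficients do not depend on time, this property is independent of $T$. By Picard iteration it is also independent of $c$. \textit{Well-posedness in $H^\infty$} is defined in the same way, with $u_0\in H^\infty$ and $F,u\in C^0_{[0,T]}H^\infty$. It implies that for some $N$
\begin{equation}\label{estN}
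\sup_{0\le t\le T}\norm{u(t)}\le C\Big(\norm{u_0}_{H^N}+\sup_{0\le t\le T}\norm{F(t)}_{H^N}\Big).
\end{equation}

The first theorem is proved under the following assumptions.
\begin{description}
\item[(A1)] Symmetry. $M$ is a smooth two-sphere of revolution with the metric $dr^2+f(r)^2d\theta^2$, where $\abs{r}<\ell$ and $\theta\in\T=\R/2\pi\mathbb{Z}$. The function $f$ is even and $f'<0$ on $(0,\ell)$.
\item[(A2)] Finite order at the equator. For some $a>0$ and some integer $m\ge1$,
\[
V(r):=f(r)^{-2}-f(0)^{-2}=a^2r^{2m}+O(r^{2m+2}).
\]
\item[(A3)] The field $B$ is real and rotation invariant, $B=\beta(r)\pd_\theta+\beta_1(r)\pd_r$.
\end{description}
Every analytic convex surface of revolution with an equatorial plane of symmetry satisfies (A1) and (A2). Lemma \ref{geo} shows that under (A1)--(A3) the condition \eqref{I} is equivalent to
\begin{equation}\label{odd}
\beta\text{ is odd, and }\beta(r)=a\kappa r^{m-1}+O(\abs{r}^m)\text{ for some }\kappa\in\R .
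\end{equation}
Note that $\kappa=0$ if $m$ is odd. The operator \eqref{Kk} is considered on $\D=\{\varphi\in H^2(\R):y^{2m}\varphi\in L^2\}$, where it has compact resolvent.

\begin{thm}\label{P}
Assume (A1)--(A3). Then \eqref{eq} is well-posed in $L^2$ if and only if \eqref{I} holds and, with $\kappa$ from \eqref{odd},
\begin{equation}\label{S}\tag{S}
\text{all eigenvalues of }K_\kappa\text{ are real and algebraically simple.}
\end{equation}
The condition \eqref{S} holds for all sufficiently small $\abs{\kappa}$. If $m$ is even, it fails for all sufficiently large $\abs{\kappa}$.
\end{thm}

\begin{remark}\label{quart}
The simplest example is the analytic convex surface
\begin{equation}\label{ex}
M=\{x_1^2+x_2^2+x_3^4=1\}\subset\R^3,\qquad B=\mu\,x_3(x_1\pd_{x_2}-x_2\pd_{x_1}).
\end{equation}
Here $r=x_3+O(x_3^7)$, $V=r^4+O(r^8)$ and $\beta=\mu x_3$, so that $m=2$ and $\kappa=\mu$. The condition \eqref{I} holds for all $\mu$. For real $\mu$ the problem is well-posed in $L^2$ exactly when $-\pd_y^2+y^4+i\mu y$ has real and simple spectrum. In particular it is well-posed for small $\abs\mu$ and ill-posed for large $\abs{\mu}$.
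\end{remark}

The second theorem shows that the failure of sufficiency has nothing to do with the topology of $M$, and is not repaired by a loss of derivatives.

\begin{thm}\label{Neg}
In each of the following cases $B$ is real and satisfies \eqref{I}, but \eqref{eq} with $c=0$ is ill-posed both in $L^2$ and in $H^\infty$, for every $T>0$.
\begin{enumerate}
\item[(a)] $M$ is any closed manifold of dimension $d\ge2$, with a suitable smooth metric and a suitable $B$. One can also take $M=\R^d$, with the metric Euclidean and $B=0$ outside a compact set.
\item[(b)] $M$ and $B$ are given by \eqref{ex}, and $\mu\ge\mu_0$.
\item[(c)] $M=\T^d$, $d\ge2$, with coordinates $(r,\theta,z)\in\T\times\T\times\T^{d-2}$, the metric is
\[
dr^2+\big(1+\varrho^2(1-\cos r)^2\big)^{-1}d\theta^2+\abs{dz}^2,
\]
and $B=\mu_0\varrho\sin r\,\pd_\theta$, for any $\varrho>0$.
\end{enumerate}
Here $\mu_0$ is an absolute constant.
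\end{thm}

\begin{remark}
As $\varrho\to0$, the operator in (c) tends to the free Schr\"odinger operator on the flat torus. Thus the theorem of \cite{Chi} does not survive small analytic perturbations of the metric.
\end{remark}

\begin{remark}
The imaginary part of $B$ does not appear in \eqref{I}, but it affects well-posedness. Take \eqref{ex} with $\mu=\varrho e^{i\pi/4}$ and small $\varrho>0$. The problem is ill-posed by Propositions \ref{osc} and \ref{grow}. It becomes well-posed when $B$ is replaced by $\re B$, by Theorem \ref{P}.
\end{remark}

For $m=2$ the operator \eqref{Kk} is the $\mathcal{PT}$-symmetric quartic oscillator. Numerical and WKB studies \cite{BBMSS} found that its eigenvalues merge in pairs and leave the real axis as $\kappa$ grows, and suggest that \eqref{S} holds on a single interval. That last statement is neither proved nor used here. No criterion is claimed outside the class (A1)--(A3).

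\section{Well-posedness}
The core of the argument is an estimate, uniform for all times, for the one-dimensional operators that describe \eqref{eq} near the equator.

\begin{defn}\label{adm}
Let $0<\delta\le\frac14$. A \textbf{model operator of size $\delta$} is
\[
K=P+ig,\qquad P=-\pd_y^2+w^2,\qquad w=y^m(1+\eta),
\]
where $\eta\in C_c^\infty(\R)$ is real and even, $g$ is smooth, and
\[
\abs{y^k\eta^{(k)}(y)}\le\delta\ \text{ for }k=0,1,2,\qquad \abs{g(y)-\kappa y^{m-1}}\le\delta\abs{y}^{m-1}.
\]
\end{defn}

\begin{prop}\label{model}
Let $\kappa\in\R$ satisfy \eqref{S}, with $\kappa=0$ if $m$ is odd. There are $\delta>0$ and $C$ such that, for every model operator of size $\delta$ with $g$ real and odd, every $\tau>0$ and every $v\in C^1_{[0,\tau]}L^2\cap C^0_{[0,\tau]}\D$,
\begin{equation}\label{mest}
\norm{v(\tau)}\le C\Big(\norm{v(0)}+\int_0^\tau\norm{(i\pd_\tau-K)v}\,d\tau'\Big).
\end{equation}
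\end{prop}

Until the end of its proof, the constants in $\lesssim$ and $\approx$ depend only on $m$ and $\kappa$. Put $U=w^2$. For $\varphi\in C_c^\infty$,
\[
\norm{P\varphi}^2=\norm{\varphi''}^2+\norm{U\varphi}^2+2\norm{w\varphi'}^2-(U''\varphi,\varphi).
\]
Since $\abs{U''}\le\frac12U^2+C$ and $P\gtrsim1$, the operator $P$ is self-adjoint on $\D$ and
\begin{equation}\label{graph}
\norm{P\varphi}\approx\norm{\varphi}_{\D}:=\norm{\varphi''}+\norm{y^m\varphi'}+\norm{y^{2m}\varphi}+\norm{\varphi}.
\end{equation}
The term $ig$ has relative bound zero. So $K$ is closed on $\D$ with compact resolvent, and
\begin{equation}\label{close}
\norm{(K-K_\kappa)\varphi}\lesssim\delta\norm{\varphi}_\D .
\end{equation}

Two standard facts are used repeatedly. First, suppose that two such operators satisfy $\norm{(K''-K')(K'-z)^{-1}}\le\frac12$. Then $z$ is in the resolvent set of $K''$, and if this holds on a circle, then $K'$ and $K''$ have the same total algebraic multiplicity inside it \cite[Ch.~IV]{Kato}. Second, if $g$ is real and odd, then $K$ commutes with $\varphi(y)\mapsto\overline{\varphi(-y)}$, so its spectrum is symmetric about $\R$. Hence, if a disc centered on $\R$ contains just one eigenvalue, that eigenvalue is real; cf.\ \cite{CGS}.

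Let $E_0<E_1<\cdots$ be the eigenvalues of $P$, and set
\[
\nu=\frac{m-1}{2m},\qquad \omega_j=E_j^\nu .
\]

\begin{lem}\label{gap}
$E_j\approx(j+1)^{\frac{2m}{m+1}}$, and there is $c_0=c_0(m)>0$ such that
\[
\abs{E_j-E_k}\ge4c_0\abs{j-k}(\omega_j+\omega_k).
\]
\end{lem}
\begin{proof}
The first claim follows from the Weyl law for $K_0$ and the min-max principle. Given the first claim, it suffices to prove $E_{j+1}-E_j\gtrsim\omega_j$ and to sum.

Let $\varphi$ be a real normalized eigenfunction with the eigenvalue $E$. The function $e=\varphi'^2+(E-U)\varphi^2$ satisfies $e'=-U'\varphi^2$. Therefore
\[
e(0)=\int_0^\infty U'\varphi^2,\qquad 2\norm{\varphi'}^2=\int_\R e=\int_\R yU'\varphi^2 .
\]
As $yU'\approx U$, the second identity gives $\int U\varphi^2\gtrsim E$. By \eqref{graph}, $\int U^2\varphi^2\lesssim E^2$. With $\sigma=1-\frac1{2m}$, H\"older's inequality now gives $\int U^\sigma\varphi^2\gtrsim E^\sigma$. Since $U'\approx U^\sigma$ for $y>0$, it follows that $e(0)\gtrsim E^\sigma$. That is, $\varphi(0)^2\gtrsim E^{\sigma-1}$ if $\varphi$ is even, and $\varphi'(0)^2\gtrsim E^\sigma$ if $\varphi$ is odd.

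Of two consecutive eigenfunctions one, $\varphi_e$, is even and the other, $\varphi_o$, is odd. Integration of the derivative of their Wronskian gives
\[
(E_{j+1}-E_j)\Big|\int_0^\infty\varphi_e\varphi_o\Big|=\abs{\varphi_e(0)\varphi_o'(0)}\gtrsim E_j^{\sigma-\frac12}=\omega_j .
\]
The integral is at most $\frac12$ in absolute value.
\end{proof}

Since $w^2\le P$ and $\nu<\frac12$, the L\"owner--Heinz inequality gives
\begin{equation}\label{LH}
\norm{y^{m-1}\varphi}\lesssim\norm{\abs{w}^{2\nu}\varphi}\le\norm{P^\nu\varphi}.
\end{equation}
So the perturbation $ig$ is as large as $\abs\kappa$ times the gaps. Perturbations of strictly lower growth are covered by general Riesz basis theorems, such as those in \cite{MS}. In this borderline case the main part of $ig$ is removed by a gauge. The next lemma extends to imaginary exponents the intertwining by integer powers of $\pd_y+w$, which is known from supersymmetric quantum mechanics \cite{AKOSW}.

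\begin{lem}\label{gauge}
Let $\kappa\in\R$, with $\kappa=0$ if $m$ is odd. For each model operator of size $\delta$ there is an operator $Q$ on $L^2$, with $\norm{Q}+\norm{Q^{-1}}\lesssim1$ and $Q\D=\D$, such that
\begin{equation}\label{Y}
Q^{-1}KQ=P+Y,\qquad \norm{Y\varphi}\lesssim\delta\norm{P^\nu\varphi}+\norm{\varphi}.
\end{equation}
If $\kappa=0$, the last term can be omitted.
\end{lem}
\begin{proof}
If $\kappa=0$, take $Q=I$ and use \eqref{LH}. Otherwise $m$ is even and $w\ge\frac12y^m$. Let $-A=-(\pd_y+w)$ be the generator of the contraction semigroup
\[
e^{-tA}\varphi(y)=\exp\Big(-\int_{y-t}^yw\Big)\varphi(y-t),\qquad \norm{e^{-tA}}\le e^{-t^{m+1}/C}.
\]
For $\lambda\ge0$ the resolvent $R_\lambda=(\lambda+A)^{-1}$ preserves the Schwartz space, and
\[
\norm{R_\lambda}\lesssim(1+\lambda)^{-1},\qquad\norm{AR_\lambda}\le2 .
\]
The space $C_c^\infty$ is invariant under the semigroup, so it is a core for $A$ and for $A^2$. On this space
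\[
\norm{A\varphi}^2=\norm{P^{\frac12}\varphi}^2-(w'\varphi,\varphi),\qquad P=-A^2+Aw+wA .
\]
The first identity, together with $\abs{w'}\le\frac12w^2+C$ and $\norm\varphi\lesssim\norm{A\varphi}$, gives $\norm{A\varphi}\approx\norm{P^{1/2}\varphi}$. The second one and \eqref{graph} then give $\norm{A^2\varphi}\approx\norm{P\varphi}$. Thus $D(A)=D(P^{1/2})$ and $D(A^2)=\D$.

Define
\[
Q=A^s,\qquad s=\frac{i\kappa}{2m}.
\]
By a theorem of Kato (\cite{Kato62}, see also \cite[Ch.~7]{Haase}), an invertible m-accretive operator on a Hilbert space satisfies $\norm{A^{it}}\le e^{\pi\abs{t}/2}$ for real $t$. So $Q^{\pm1}$ are uniformly bounded on $L^2$. They commute with $A$, so they are also uniformly bounded on $\D$, on $D(P^{1/2})$ and, by interpolation, on $D(P^\nu)$.

It remains to compute $[Q,P]$. One has $[P,A]=-2w'A-w''$ and $[R_\lambda,w']=-R_\lambda w''R_\lambda$. Hence, on Schwartz functions,
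\begin{equation}\label{comm}
[R_\lambda,P]=R_\lambda[P,A]R_\lambda=-2w'AR_\lambda^2+N_\lambda,\qquad N_\lambda=R_\lambda w''R_\lambda(2AR_\lambda-1).
\end{equation}
To bound $N_\lambda$, note that
\[
\norm{w^{\frac12}R_\lambda\varphi}^2=\re(AR_\lambda\varphi,R_\lambda\varphi)\lesssim(1+\lambda)^{-1}\norm{\varphi}^2 .
\]
By H\"older's inequality, $\norm{w^\gamma R_\lambda}\lesssim(1+\lambda)^{\gamma-1}$ for $0\le\gamma\le\frac12$. The same holds for $R_\lambda^*$, which is conjugate to $R_\lambda$ by the reflection $y\mapsto -y$. As $\abs{w''}\lesssim w^{2\gamma}$ with $2\gamma=1-\frac2m$, this gives
\begin{equation}\label{Nl}
\norm{N_\lambda}\lesssim(1+\lambda)^{-1-\frac2m}.
\end{equation}

Let $k=\sin(\pi s)/(\pi s)$, so that $z^s=k\int_0^\infty\lambda^sz(\lambda+z)^{-2}d\lambda$. By the functional calculus, $Q\varphi=\lim_{\Lambda\to\infty}Q_\Lambda\varphi$ for $\varphi\in D(A)$, where
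\[
Q_\Lambda=k\int_0^\Lambda\lambda^sAR_\lambda^2\,d\lambda=k\Lambda^{1+s}R_\Lambda-ks\int_0^\Lambda\lambda^sR_\lambda\,d\lambda .
\]
The second form comes from $AR_\lambda^2=\pd_\lambda(\lambda R_\lambda)$. Applying \eqref{comm} to it gives
\[
[Q_\Lambda,P]=k\Lambda^{1+s}[R_\Lambda,P]+2sw'Q_\Lambda-ks\int_0^\Lambda\lambda^sN_\lambda\,d\lambda .
\]
For $\varphi,\psi\in C_c^\infty$,
\[
\Lambda([R_\Lambda,P]\varphi,\psi)=-2\Lambda(R_\Lambda^2A\varphi,w'\psi)+\Lambda(N_\Lambda\varphi,\psi)\to0 .
\]
Therefore
\[
QP=(P+2sw')Q+N,\qquad N=-ks\int_0^\infty\lambda^sN_\lambda\,d\lambda,
\]
on $C_c^\infty$, and by density on $\D$. By \eqref{Nl}, $\norm{N}\lesssim1$. This proves \eqref{Y} with
\[
Y=iQ^{-1}\Big(g-\frac{\kappa}{m}w'\Big)Q-Q^{-1}N .
\]
Indeed, $\abs{g-\frac\kappa mw'}\lesssim\delta\abs{y}^{m-1}$, so the bound follows from \eqref{LH} and the boundedness of $Q$ on $D(P^\nu)$.
\end{proof}

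\begin{proof}[Proof of Proposition \ref{model}]
Let $G(z)=(P-z)^{-1}$, and let $D_j$ be the disjoint discs $\abs{z-E_j}<c_0\omega_j$. Outside their union
\begin{equation}\label{PG}
\norm{P^\nu G(z)}=\sup_j\frac{\omega_j}{\abs{E_j-z}}\le c_0^{-1}.
\end{equation}
If $m\ge2$, then $\omega_j\to\infty$, so $\norm{G(z)}\to0$ as $z\to\infty$ outside the discs, uniformly in $\eta$. If $m=1$, the last term in \eqref{Y} is absent. In both cases there is $\rho_0$ such that, for all small $\delta$,
\begin{equation}\label{half}
\norm{YG(z)}\le\tfrac12\qquad\text{for }\abs{z}\ge\rho_0,\ z\notin\textstyle\bigcup_jD_j .
\end{equation}
For these $z$,
\begin{equation}\label{res}
\abs{([(P+Y-z)^{-1}-G(z)]\varphi,\psi)}\le2\norm{YG(z)\varphi}\,\norm{G(\bar z)\psi}\lesssim\norm{P^\nu G(z)\varphi}\,\norm{G(\bar z)\psi}.
\end{equation}
Fix $\rho_1>\rho_0$ such that the circle $\abs z=\rho_1$ misses the spectrum of $K_\kappa$, and such that every $D_j$ that meets $\{\abs z\ge\rho_1\}$ lies in $\{\abs z>\rho_0\}$. By Lemma \ref{gap}, $\rho_1$ can be chosen independently of $\delta$, $\eta$ and $g$. For an eigenvalue $\lambda$ of $K$, let $\Pi_\lambda$ be the Riesz projection of $P+Y=Q^{-1}KQ$.

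\textit{Low eigenvalues.} Surround the finitely many eigenvalues of $K_\kappa$ in $\abs z<\rho_1$ by small disjoint discs centered at them. On the rest of $\{\abs{z}\le\rho_1\}$, \eqref{close} gives $\norm{(K-K_\kappa)(K_\kappa-z)^{-1}}\le\frac12$ for small $\delta$. By \eqref{S}, the eigenvalues of $K$ with $\abs\lambda\le\rho_1$ are then simple and real. Their number and the norms of their projections are uniformly bounded.

\textit{High eigenvalues.} By \eqref{half}, an eigenvalue with $\abs\lambda>\rho_1$ is simple and is the only one in some $D_j$. Hence it is real. Let $\Pi_j^0$ be the eigenprojections of $P$. For $z\in\pd D_j$, Lemma \ref{gap} gives
\[
\frac{\omega_j+\omega_k}{\abs{E_k-z}}\lesssim\frac1{1+\abs{j-k}},
\]
and consequently
\[
\norm{P^\nu G(z)\varphi}^2+\omega_j^2\norm{G(z)\varphi}^2\lesssim d_j(\varphi)^2:=\sum_k\frac{\norm{\Pi_k^0\varphi}^2}{(1+\abs{j-k})^2}.
\]
Integration of \eqref{res} over $\pd D_j$ yields $\abs{((\Pi_\lambda-\Pi_j^0)\varphi,\psi)}\lesssim d_j(\varphi)d_j(\psi)$. Since $\sum_jd_j(\varphi)^2\lesssim\norm{\varphi}^2$, the two cases together give
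\begin{equation}\label{unc}
\sum_\lambda\abs{(\Pi_\lambda\varphi,\psi)}\lesssim\norm{\varphi}\norm{\psi}.
\end{equation}

\textit{Conclusion.} Let $\varphi,\psi$ be finite combinations of eigenfunctions of $P$. The integral of \eqref{res} over the circle $\abs z=\frac12(E_j+E_{j+1})$, which misses the discs, is $O(E_j^{-1})$. Hence $\sum_\lambda(\Pi_\lambda\varphi,\psi)=(\varphi,\psi)$. By \eqref{unc} this extends to all $\varphi,\psi\in L^2$. With $\tilde v=Q^{-1}v$ and $\tilde F=Q^{-1}(i\pd_\tau-K)v$, it follows that
\[
(\tilde v(\tau),\psi)=\sum_\lambda\Big(e^{-i\tau\lambda}(\Pi_\lambda\tilde v(0),\psi)-i\int_0^\tau e^{-i(\tau-\tau')\lambda}(\Pi_\lambda\tilde F(\tau'),\psi)\,d\tau'\Big).
\]
All $\lambda$ are real, so \eqref{unc} implies \eqref{mest}.
\end{proof}

\begin{coro}\label{small}
The condition \eqref{S} holds for all sufficiently small real $\kappa$.
\end{coro}
\begin{proof}
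Take $\eta=0$. By \eqref{LH} and \eqref{PG}, $\norm{\kappa y^{m-1}G(z)}\le\frac12$ outside $\bigcup_jD_j$ for small $\kappa$. So the spectrum of $K_\kappa$ consists of one simple eigenvalue in each $D_j$, and these are real.
\end{proof}

The estimate is now transferred to a surface satisfying (A1)--(A3). The two parts of $B$ are its odd and even parts under $\theta\mapsto-\theta$, so both are smooth. They vanish at the poles, and in particular $\beta$ is bounded. The form $\beta_1\,dr$ is closed, so $\beta_1\pd_r=\nabla\phi$ for a smooth real function $\phi$. The substitution $u=e^{-\phi/2}\tilde u$ removes this term and changes only $c$. It affects neither \eqref{I} nor well-posedness. In the proof of Theorem \ref{P} it is therefore assumed that
\begin{equation}\label{red}
B=\beta(r)\pd_\theta,\qquad c=0 .
\end{equation}
On the unit cotangent bundle $S^*M$, let $X$ be the generator of the geodesic flow $\Phi_t$, and let $p=\xi_\theta=f^2\dot\theta$ be the Clairaut integral. Then $b=\langle B,\dot\gamma\rangle=p\beta(r)$ is a smooth function on $S^*M$. The set $\Sigma=\{\abs p=f(0)\}$ consists of the two equatorial orbits.

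\begin{lem}\label{geo}
The conditions \eqref{I} and \eqref{odd} are equivalent. If they hold, there is a real function $q\in C^\infty(S^*M\setminus\Sigma)$ with $Xq=b$.
\end{lem}
\begin{proof}
If $0<\abs p<f(0)$, then $\dot r^2=p^2(E-V(r))$ with $E=p^{-2}-f(0)^{-2}$, and every $E>0$ occurs. So $r$ oscillates between $\pm r_E$, where $V(r_E)=E$, and
\begin{equation}\label{bdt}
b\,dt=\pm\frac{\beta(r)\,\abs{dr}}{\sqrt{E-V(r)}},
\end{equation}
where the sign is that of $p$.

Assume \eqref{I}. Then the integral over a period vanishes, so the even part $\beta_e$ of $\beta$ satisfies $\int_0^{r_E}\beta_e(E-V)^{-1/2}dr=0$. Multiplying by $(E'-E)^{-1/2}$ and integrating over $0<E<E'$ gives $\pi\int_0^{r_{E'}}\beta_e\,dr=0$ for all $E'$. Thus $\beta$ is odd. If $\beta$ vanished at $0$ to an exact order $l<m-1$, the integral of \eqref{bdt} over $0<r<r_E$ would have size $r_E^{l+1-m}$, which is unbounded as $E\to0$. This proves \eqref{odd}.

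Assume \eqref{odd}, and let $W=V^{1/2}$ on $(0,\ell)$. Then $W'>0$, $W'\sim amr^{m-1}$ at $0$, and $W'\to\infty$ at $\ell$. So $\abs\beta\le CW'$, and
\[
\int_0^{r_E}\frac{\abs\beta\,dr}{\sqrt{E-W^2}}\le\frac{C\pi}2 .
\]
Each complete passage between $-r_E$ and $r_E$ contributes zero, since $\beta$ is odd. On the meridians and on the equator $b=0$. This proves \eqref{I}.

Outside $\Sigma$ every orbit crosses $\{r=0\}$ transversally, and $r$ is periodic along it. The period $\tau$ is the second return time to $\{r=0\}$, so it is a smooth invariant function on $S^*M\setminus\Sigma$. The function $b\circ\Phi_t$ is $\tau$-periodic with mean zero. Integration by parts shows that $q=\tau^{-1}\int_0^\tau t\,(b\circ\Phi_t)\,dt$ satisfies $Xq=b$.
\end{proof}

Near the equator the variables are separated. On functions of the form
\begin{equation}\label{sep}
f(r)^{-\frac12}e^{-in\theta-in^2t/f(0)^2}u_n(t,r),\qquad n\in\mathbb Z,
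\end{equation}
the operator $L$ acts on $u_n$ as
\begin{equation}\label{Ln}
i\pd_t-\big(-\pd_r^2+n^2V+in\beta+V_0\big),\qquad V_0=f^{-\frac12}(f^{\frac12})''.
\end{equation}
Near $r=0$ write
\[
V=a^2r^{2m}(1+\eta_0(r))^2,\qquad \beta=ar^{m-1}(\kappa+\eta_1(r)),
\]
where $\eta_0,\eta_1$ are smooth and vanish at $0$, and $\eta_0$ is even. Fix an even $\zeta\in C_c^\infty((-2,2);[0,1])$ with $\zeta=1$ on $[-1,1]$. For small $r_0>0$ and $n\ge1$ put
\begin{equation}\label{scale}
\begin{gathered}
\eps=(an)^{-\frac1{m+1}},\qquad r=\eps y,\qquad t=\eps^2\tau,\\
\eta(y)=\zeta(r/r_0)\eta_0(r),\qquad g(y)=y^{m-1}\big(\kappa+\zeta(r/r_0)\eta_1(r)\big).
\end{gathered}
\end{equation}
These functions define a model operator $K$ of size $O(r_0)$, uniformly in $n$. For $\abs r\le r_0$ the operator \eqref{Ln} equals $\eps^{-2}(i\pd_\tau-K)-V_0$.

\begin{prop}\label{apri}
Assume (A1)--(A3), \eqref{red}, \eqref{I} and \eqref{S}. Then \eqref{est} holds for every $u\in C^1_{[0,T]}L^2\cap C^0_{[0,T]}H^2$, with $u_0=u(0)$ and $F=Lu$.
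\end{prop}
\begin{proof}
By \eqref{odd}, the function $g$ in \eqref{scale} is real and odd. Fix $r_0$ so small that Proposition \ref{model} applies for all $n\ge1$. The estimate \eqref{mest} is invariant under the rescaling. Negative $n$ reduce to positive $n$ by $r\mapsto-r$, and for $n=0$ the spatial operator is symmetric. Summing over $n$ by the Parseval and Minkowski inequalities shows that any $v$ in the class of the proposition that is supported in $\abs r\le r_0$ satisfies
\begin{equation}\label{band}
\norm{v(t)}\lesssim\norm{v(0)}+\int_0^t(\norm{Lv}+\norm{v})\,dt' .
\end{equation}
The last term accounts for $V_0$.

Choose $\chi\in C^\infty(\R;[0,1])$ with $\chi=1$ near $\pm f(0)$ and $\chi(p)=0$ for $\abs p\le f(r_0/2)$. Let $\Psi_0$ and $\Psi_1$ be classical pseudodifferential operators of order $0$ whose principal symbols on $S^*M$ are
\[
\psi_0=\chi(p),\qquad\psi_1=(1-\chi(p))e^{q/2}.
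\]
Since $\abs p\le f(r)$, the symbol $\psi_0$ is supported in $\abs r\le r_0/2$. So $\Psi_0$ can be chosen with $\Psi_0u$ always supported in $\abs r\le r_0$.

The principal symbols of $[\Psi_j,\Delta]$ and $B$ on $S^*M$ are $-2iX\psi_j$ and $ib$. As $X\psi_0=0$ and $2X\psi_1=b\psi_1$, the operators
\[
L\Psi_0-\Psi_0L\qquad\text{and}\qquad(i\pd_t+\Delta)\Psi_1-\Psi_1L
\]
have order $0$. Apply \eqref{band} to $\Psi_0u$. Use the unitarity of $e^{it\Delta}$ on $L^2$ for $\Psi_1u$, and on $H^{-1}$ for $u$. Since $\Psi_0+\Psi_1$ is elliptic, this gives
\[
\norm{u(t)}\lesssim\norm{\Psi_0u(t)}+\norm{\Psi_1u(t)}+\norm{u(t)}_{H^{-1}}\lesssim\norm{u(0)}+\int_0^t(\norm{Lu}+\norm{u})\,dt'.
\]
Gronwall's inequality gives \eqref{est}.
\end{proof}

On each Fourier mode in $\theta$, the operator $\Delta+\beta\pd_\theta$ is a bounded perturbation of a self-adjoint one. So \eqref{eq} is uniquely solvable mode by mode. By Proposition \ref{apri} the propagators are bounded on $[0,T]$ uniformly in the mode. Their direct sum and Duhamel's formula give the solution in $C^0_{[0,T]}L^2$. This proves the sufficiency in Theorem \ref{P}.

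\section{Ill-posedness}
The source of the instability is visible in the model equation $i\pd_\tau v=K_\kappa v$, which is treated first. Its growing solutions are then moved to the manifold.

\begin{prop}\label{osc}
Let $m$ be even. Then $K_\kappa$ has an eigenvalue with positive imaginary part if $\kappa$ is real and $\abs\kappa$ is sufficiently large. The same is true if $\kappa=\varrho e^{i\pi/4}$ and $\varrho>0$ is sufficiently small.
\end{prop}
\begin{proof}
The reflection $y\mapsto-y$ conjugates $K_\kappa$ to $K_{-\kappa}$. Let $E_k,\varphi_k$ be the eigenvalues and normalized eigenfunctions of $K_0$. For small $\kappa$, analytic perturbation theory gives the eigenvalue
\[
E_0+\kappa^2\sum_{k\ge1}\frac{\abs{(y^{m-1}\varphi_0,\varphi_k)}^2}{E_k-E_0}+O(\kappa^4).
\]
The sum is positive, which proves the second claim.

For real $\kappa$ the spectrum is symmetric about $\R$. So if the first claim fails, the spectrum of $K_\kappa$ is real along a sequence $\kappa\to+\infty$. Put $\alpha=\frac{m+1}{2m}$, so that $\alpha>\frac12$. Let $\mathfrak b$ be the standard Brownian bridge on $[0,1]$. The Feynman--Kac formula and the substitution $y=\tau^{-1/(2m)}x$ give, for $\tau>0$,
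\begin{equation}\label{FK}
\sqrt{4\pi}\,\tau^\alpha\tr e^{-\tau K_\kappa}=\mathbb E\int_\R\exp\Big(-\int_0^1\big(x_s^{2m}+i\kappa\tau^\alpha x_s^{m-1}\big)ds\Big)dx,\qquad x_s=x+\sqrt2\,\tau^\alpha\mathfrak b_s .
\end{equation}
For real potentials, that is for $i\kappa\in\R$, this is the usual trace formula \cite{Simon}. It extends to all $\kappa$ because both sides are entire. On the left, $e^{-\tau K_\kappa}$ is holomorphic in $\kappa$ \cite[Ch.~IX]{Kato} and locally bounded as a map from $L^2$ to $\D$. The inclusion $\D\subset L^2$ is of trace class, as $\sum E_k^{-1}<\infty$. On the right, Jensen's inequality gives
\[
\int_0^1x_s^{2m}ds\ge\Big(x+\sqrt2\,\tau^\alpha\int_0^1\mathfrak b_s\,ds\Big)^{2m}.
\]
After a translation in $x$, the integrand is therefore at most $Ce^{-x^{2m}/2}$ as long as $\kappa\tau^\alpha$ is bounded.

Define
\[
Z_\kappa(t)=\sqrt{4\pi}\,\kappa^{-1}\tr\exp(-t\kappa^{-1/\alpha}K_\kappa),\qquad J(\sigma)=\int_\R e^{-x^{2m}-i\sigma x^{m-1}}dx .
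\]
By \eqref{FK} and dominated convergence, $Z_\kappa(t)\to t^{-\alpha}J(t^\alpha)$ for each $t>0$ as $\kappa\to\infty$. By Lidskii's theorem, $Z_\kappa(t)$ is a positive multiple of $\sum_\lambda\exp(-t\kappa^{-1/\alpha}\lambda)$, where the eigenvalues are counted with algebraic multiplicity. Along the chosen sequence they are real. So $Z_\kappa$ extends holomorphically to $\re t>0$, with $\abs{Z_\kappa(t)}\le Z_\kappa(\re t)$. By Vitali's theorem the convergence holds in this half-plane, and in the limit
\[
\abs{J(t^\alpha)}\le\Big(\frac{\abs t}{\re t}\Big)^\alpha J(0).
\]

Since $\alpha>\frac12$, this bounds $J$ on the rays $\arg\sigma=\pm\frac\pi4$. The function $J$ is even, so it is bounded on both diagonals. It is entire of order at most $1/\alpha<2$. By the Phragm\'en--Lindel\"of principle it is bounded in the four sectors between the diagonals, and hence constant. This contradicts $J''(0)=-\int x^{2m-2}e^{-x^{2m}}dx<0$.
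\end{proof}

\subsection{Approximate solutions near a closed geodesic}
In this subsection $M$ has any dimension $d\ge2$, and only the following local structure is assumed.
\begin{description}
\item[(B)] $M$ contains a band $(-r_1,r_1)\times\T\times\T^{d-2}$ on which the metric is $dr^2+f(r)^2d\theta^2+\abs{dz}^2$, with $f$ even and satisfying (A2). On this band $c=0$ and $B=\beta(r)\pd_\theta$, where $\beta=a\kappa r^{m-1}+O(\abs r^m)$ for some $\kappa\in\mathbb C$.
\end{description}
The formulas \eqref{sep}--\eqref{scale} apply to functions independent of $z$. With $K$ given by \eqref{scale}, set
\[
K^{(n)}=K+\eps^2\zeta(r/r_0)V_0(r).
\]
For a function $v(\tau,y)$ define
\begin{equation}\label{Tn}
\mathcal T_nv=\eps^{-\frac12}f(r)^{-\frac12}e^{-in\theta-in^2t/f(0)^2}\,\zeta(2r/r_0)\,v(t/\eps^2,r/\eps).
\end{equation}
This function is supported in $\abs r\le r_0$, so
\begin{equation}\label{LT}
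L\mathcal T_nv=\eps^{-2}\mathcal T_n(i\pd_\tau-K^{(n)})v+\mathcal E_nv .
\end{equation}
The error $\mathcal E_nv$ comes from the commutator $[\pd_r^2,\zeta(2r/r_0)]$. It is supported in $r_0/2\le\abs r\le r_0$, and
\begin{equation}\label{En}
\norm{\mathcal E_nv}\lesssim\eps^{-1}\norm{v}_{H^1(\abs y\ge r_0/2\eps)}.
\end{equation}

\begin{lem}\label{necS}
Assume (B) with real $\kappa$. If \eqref{eq} is well-posed in $L^2$, then \eqref{S} holds.
\end{lem}
\begin{proof}
Suppose that \eqref{S} fails. The eigenvalues of $K_\kappa$ are geometrically simple, since the Wronskian of two eigenfunctions for the same eigenvalue is constant and integrable. So $K_\kappa$ has either an eigenvalue with $\im\lambda>0$, or a real eigenvalue with a Jordan chain $(K_\kappa-\lambda)\varphi_1=\varphi_0$. In both cases let $\varphi_0$ be the eigenfunction, and put
\[
v=e^{-i\tau\lambda}\varphi_0\qquad\text{or}\qquad v=e^{-i\tau\lambda}(\varphi_1-i\tau\varphi_0),
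\]
respectively. Then $v\in C^1([0,\infty);\D)$ solves $i\pd_\tau v=K_\kappa v$, and $\norm{v(\tau)}\to\infty$.

Fix $r_0$ and $\tau_1$. By \eqref{LT} and \eqref{En},
\[
\int_0^{\eps^2\tau_1}\norm{L\mathcal T_nv}\,dt\lesssim\int_0^{\tau_1}\Big(\norm{(K^{(n)}-K_\kappa)v}+\eps\norm{v}_{H^1}\Big)d\tau .
\]
The difference $K^{(n)}-K_\kappa$ is multiplication by a function that is $O(1+y^{2m})$ and tends to zero pointwise as $n\to\infty$. So the right side tends to zero. Letting $n\to\infty$ in \eqref{est} on $[0,\eps^2\tau_1]$ gives $\norm{v(\tau_1)}\le C\norm{v(0)}$, with $C$ independent of $\tau_1$. This is a contradiction.
\end{proof}

A non-real eigenvalue gives much faster growth.

\begin{prop}\label{grow}
Assume (B) with $m\ge2$, and suppose that $K_\kappa$ has an eigenvalue $\lambda$ with $\im\lambda>0$. Then there are $c_1>0$ and smooth functions $u_n$, supported in the band, such that for all $N$ and $T$, all large $n$ and $0\le t\le T$,
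\[
\norm{u_n(0)}_{H^N}\le n^{C_N},\qquad\norm{Lu_n(t)}_{H^N}\le e^{-c_1n},\qquad\norm{u_n(t)}\ge c_1\exp\big(c_1tn^{\frac2{m+1}}\big).
\]
In particular \eqref{est} and \eqref{estN} fail.
\end{prop}
\begin{proof}
By \eqref{close}, $\norm{(K^{(n)}-K_\kappa)\varphi}\lesssim(r_0+\eps^2)\norm\varphi_\D$. Fix a small $r_0$. Then for large $n$ the operator $K^{(n)}$ has an eigenvalue $\lambda_n$ with $\abs{\lambda_n-\lambda}\le\frac12\im\lambda$. Let $\varphi_n$ be a normalized eigenfunction.

For a bounded real Lipschitz function $\Theta$, the real part of $((K^{(n)}-\lambda_n)\varphi_n,e^{2\Theta}\varphi_n)=0$ is Agmon's identity
\[
\norm{(e^\Theta\varphi_n)'}^2+\int\big(w^2-\Theta'^2-\im g-\re\lambda_n+O(\eps^2)\big)\abs{e^\Theta\varphi_n}^2=0 .
\]
Apply it to truncations of $\Theta=\abs y^{m+1}/(2m+2)$. As $w^2-\Theta'^2\ge\frac14y^{2m}$, the bracket is at least $1$ outside a fixed interval. Hence $\norm{e^\Theta\varphi_n}_{H^1}\lesssim1$. Since $\eps^{-m-1}=an$, for some $c_2>0$
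\begin{equation}\label{ag}
\norm{\varphi_n}_{H^1(\abs y\ge r_0/2\eps)}\lesssim e^{-c_2n}.
\end{equation}
Each derivative of the coefficients of $K^{(n)}$ is bounded by a power of $n$ on $\abs y\le r_0/\eps$. Differentiating the eigenvalue equation therefore bounds the $H^{N+1}$ norm of $\varphi_n$, on any subinterval, by a power of $n$ times its $H^1$ norm there.

Let $u_n=\mathcal T_n(e^{-i\tau\lambda_n}\varphi_n)$. The first inequality follows from the derivative bounds. By \eqref{ag},
\[
\norm{u_n(t)}\approx\exp(t\eps^{-2}\im\lambda_n),\qquad \eps^{-2}\im\lambda_n\approx n^{\frac2{m+1}},
\]
which is the third inequality. In \eqref{LT} only the error term remains. Its $H^N$ norm is at most $n^{C_N}\exp(CTn^{2/(m+1)}-c_2n)$. As $m\ge2$, this gives the second inequality.
\end{proof}

\subsection{Proofs of the theorems}
The necessity of \eqref{I} is due to Ichinose \cite{Ich87}, \cite{Ich88}. The standard semiclassical argument is included for completeness.

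\begin{lem}\label{necI}
If \eqref{eq} is well-posed in $L^2$ on a closed manifold, then \eqref{I} holds.
\end{lem}
\begin{proof}
Let $\gamma$ be a unit speed geodesic on $[0,2s_1]$, with initial and final covectors $z_0$ and $z_1$. Let $u_h$ solve $Lu_h=0$, where $u_h(0)$ are normalized coherent states concentrating at $z_0$ as $h\to0$. By \eqref{est}, $v(s)=u_h(hs)$ satisfies $\norm{v(s)}\le C$ on $[0,s_1]$ for small $h$. Let $\sigma_s\in C_c^\infty(T^*M)$ solve
\[
\pd_s\sigma+\{\abs\xi^2,\sigma\}-2\langle\re B,\xi\rangle\sigma=0,\qquad0\le\sigma_{s_1}\le1,\qquad\sigma_{s_1}(z_1)=1 .
\]
Since $\pd_sv=ih(\Delta+B+c)v$, the semiclassical calculus gives $\frac d{ds}(\mathrm{Op}_h(\sigma_s)v,v)=O(h)$. Letting $h\to0$ yields
\[
\exp\Big(-\int_0^{2s_1}\langle\re B,\dot\gamma\rangle\Big)=\sigma_0(z_0)\le C^2 .
\]
Reversing $\gamma$ gives the bound of the opposite sign.
\end{proof}

\begin{proof}[Proof of Theorem \ref{P}]
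Sufficiency was proved in Section 3. Conversely, suppose that \eqref{eq} is well-posed in $L^2$, and make the reduction \eqref{red}. Lemma \ref{necI} gives \eqref{I}. By Lemma \ref{geo}, (B) holds with real $\kappa$, so Lemma \ref{necS} gives \eqref{S}. The last two statements follow from Corollary \ref{small} and Proposition \ref{osc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Neg}]
Let $m=2$. By Proposition \ref{osc} there is $\mu_0>0$ such that $K_\kappa$ has an eigenvalue in the upper half-plane for all $\kappa\ge\mu_0$. By Proposition \ref{grow}, it suffices to check in each case that \eqref{I} holds and that (B) holds with such a $\kappa$.

(a) The torus $\T^{d-1}$ embeds in $\R^d$ as a hypersurface. So any coordinate ball of $M$ contains a copy of $[-3,3]\times\T^{d-1}$. Give this band the metric $dr^2+(1+r^4)^{-1}d\theta^2+\abs{dz}^2$, and extend the metric smoothly to $M$. If $M=\R^d$, make it Euclidean outside the ball. Let $B=\mu_0\,r\zeta(r)\pd_\theta$ on the band and $B=0$ elsewhere. Then (B) holds with $\kappa=\mu_0$.

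While a geodesic stays in the band, $p=\xi_\theta$ and $\dot z$ are constant. If $p=0$, then $\langle B,\dot\gamma\rangle=0$. Otherwise $\dot r^2=p^2(E-r^4)$ for a constant $E\ge0$. If $E=0$, the integrand again vanishes. If $E>0$, the motion consists of monotone passages over a symmetric interval, which ends either at the turning points $\pm E^{1/4}$ or at $\pm3$. By \eqref{bdt}, each complete passage contributes zero to the integral in \eqref{I}. An incomplete passage contributes at most
\[
\mu_0\int_{r^4<E}\frac{\abs r\,dr}{\sqrt{E-r^4}}=\frac{\pi\mu_0}2 .
\]
A geodesic segment contains at most two incomplete passages, so \eqref{I} holds.

(b) This follows from Remark \ref{quart} and Lemma \ref{geo}.

(c) Here $V=W^2$ and $\beta=\mu_0W'$, with $W=\varrho(1-\cos r)$. So (B) holds with $a=\varrho/2$ and $\kappa=2\mu_0$. Along a geodesic, $\langle B,\dot\gamma\rangle=\mu_0pW'$ and $\ddot r=-p^2WW'$. Hence $Z=\dot r+ipW(r)$ satisfies
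\[
\dot Z=ipW'Z .
\]
If $Z\equiv0$, then $pW\equiv0$, and so $pW'\equiv0$. Otherwise $Z$ never vanishes, and $\int pW'\,dt$ is the change of $\arg Z$. As $W\ge0$, the point $Z$ stays in a closed half-plane, so this change is at most $\pi$. Thus \eqref{I} holds.
\end{proof}

\end{document}
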